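\documentclass[10pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{discussion}[equation]{Discussion}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\ints}{\mathbb Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\frakm}{\mathfrak m}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
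\DeclareMathOperator{\Tr}{Tr}

\title{Hilbert functions and regularity of isolated zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the regularity of the isolated zeros of a polynomial system
independently of the number of variables, of the field, and of the other
components of the zero set. For equations of degree at most $d$, any $N$
isolated zeros have regularity $O(d\log N+\log^2N)$. For non-reduced
subschemes of length $N$ the bound is $O(d\log N+\log^3N)$. Thus a
polylogarithmic form of the Cayley--Bacharach bound of Eisenbud, Green and
Harris holds without a regular sequence. Our general estimate is
asymptotically sharp in large degree. We deduce polylogarithmic degree bounds
for Gr\"obner bases of zero-dimensional ideals, and a form of the
Chardin--Philippon bound on Hilbert functions that does not involve the
codimension. Finally, we show that an integral curve cut out in bounded degree
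has regularity polylogarithmic in its degree.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper is about the constraints that the degrees of equations place on the
Hilbert function of a finite subscheme of projective space. When the equations
form a regular sequence, these constraints are the subject of the
Eisenbud--Green--Harris conjecture \cite{EGH93,EGH96}. We ask what remains of
them when the equations are only assumed to have isolated zeros at the points
in question.

The conjecture says that an ideal containing a regular sequence has the Hilbert
function of an ideal containing powers of the variables of the same degrees.
The latter were classified by Clements and Lindstr\"om \cite{CL69}. Caviglia
and Kummini \cite{CK14} used embeddings of posets of Hilbert functions to reduce
the refinement for Betti numbers, the lex-plus-powers conjecture, to the
Artinian case. Both conjectures are proved in characteristic zero in the recent
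preprints \cite{OAI26a,OAI26b}. A principal geometric consequence is a
Cayley--Bacharach theorem in which the ambient dimension does not appear: a
subscheme of length $N$ of a zero-dimensional complete intersection of quadrics
has regularity at most $\log_2N$, and similarly in higher degree
(Discussion~\ref{disc:EGH}).

The hypothesis of that theorem is global. It excludes affine systems with
positive-dimensional solutions at infinity, as well as points residual to an
excess component, and it cannot always be restored by adding equations of the
same degree (Example~\ref{ex:excess}). For such systems in $\PP^n$, with
equations of degree at most $d$, Chardin and Philippon \cite{CP99} bound the
regularity of the isolated zeros by $n(d-1)$; see also Lazard \cite{Laz83}. Ein
and Lazarsfeld \cite{EL19} prove Cayley--Bacharach theorems in the presence of
excess components. These results involve $n$, which may be comparable to $N$.
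We know of no earlier bound that is independent of $n$ and subpolynomial in
$N$.

We use the following notation. Let $\Bbbk$ be a field and
$A=\Bbbk[x_0,\ldots,x_n]$, with homogeneous maximal ideal $\frakm$. Write
$V(I)=\Proj A/I$. For a closed subscheme $X\subseteq\PP^n$ with saturated ideal
$I_X$, set $H_X(j)=\dim_\Bbbk(A/I_X)_j$ and $\reg X=\reg(A/I_X)$. If $\Gamma$ is
finite of degree $N\geq1$, then $\reg\Gamma$ is the least $j$ with
$H_\Gamma(j)=N$. It is also the index of the last row of the Betti table of
$A/I_\Gamma$. For $d\ge1$, we say that $\Gamma$ is \emph{isolated in degree
$d$} if there is an ideal $I\subseteq I_\Gamma$, generated by forms of degree
at most $d$, such that every point of $\Gamma$ is an isolated point of $V(I)$.
Nothing is assumed about the rest of $V(I)$.

Our main result is Theorem~\ref{thm:main}, which bounds the regularity of such
a subscheme by means of its Hilbert function. In particular, over every field
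and with $\lambda=\lfloor\log_2N\rfloor+1$,
\[
\reg\Gamma\leq\lambda(d+\lambda+1)\quad\text{if $\Gamma$ is geometrically
reduced},\qquad
\reg\Gamma\leq\lambda(d+\lambda^2+1)\quad\text{in general}.
\]
In other words, if a finite scheme fails to impose independent conditions in
degree $\lambda(d+\lambda^2+1)$, then the hypersurfaces of degree $d$ that
contain it all contain one curve through one of its points.

The theorem gives the right asymptotics when $d\to\infty$ and $N=d^\tau$ with
$\tau$ not an integer (Corollary~\ref{cor:sharp}). For fixed $d$ it falls short
of the single logarithm that holds for complete intersections. We do not know
whether that sharper bound holds for all isolated subschemes.

As applications we bound the degrees of Gr\"obner bases of zero-dimensional
ideals (Corollary~\ref{cor:GB}), remove the codimension from the
Chardin--Philippon lower bound on Hilbert functions
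(Corollary~\ref{cor:hilbert}), and bound the diameters of certain Cayley graphs
(Corollary~\ref{cor:sumsets}). In Section~\ref{sec:curves} we show that an
integral curve of degree $\delta$ cut out by forms of degree at most $d$ has
regularity $O(d\log^3(2d\delta))$.

The proof lowers the ambient dimension from $n$ to about $\log N$. A generic
projection of $\Gamma$ to that dimension satisfies an equation of degree about
$\log N$. Differentiating the equation with respect to the projection gives a
rational map of low degree back to $\PP^n$. This device is Kronecker's; see
\cite{GLS01}. We then run the Koszul argument of \cite{CP99} on the image of
the map. We have no control over the singularities of this image, so we replace
its coordinate ring by a summand of a Frobenius pushforward. Such modules are a
familiar substitute for Cohen--Macaulay modules; see, for instance,
\cite{Ma23}. The proofs do not use \cite{OAI26a,OAI26b}.

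\section{Isolated subschemes}
\label{sec:isolated}

Being isolated in degree $d$ is preserved by passing to a subscheme, by
extending the field, and by embedding $\PP^n$ linearly in a larger projective
space. The last two operations do not change the Hilbert function.

Let $\Gamma$ be finite and $\Bbbk$ infinite. Choose a linear form $z$ that
vanishes at no point of $\Gamma$. Division by $z^j$ identifies
$H^0(\calO_\Gamma(j))$ with the algebra $O=H^0(\calO_\Gamma)$. Let
$F_j\subseteq O$ be the image of $A_j$. Then
\begin{equation}
\label{eq:filtration}
F_j\subseteq F_{j+1},\qquad F_iF_j\subseteq F_{i+j},\qquad
F_j\simeq(A/I_\Gamma)_j,\qquad \reg\Gamma=\min\{j:F_j=O\}.
\end{equation}

\begin{discussion}[\textbf{Complete intersections}]
\label{disc:EGH}
Suppose that $I_\Gamma$ contains a regular sequence of $n$ forms of degree
$d\geq2$, and write $\reg\Gamma=m(d-1)+s$ with $0\leq s<d-1$. By the
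Eisenbud--Green--Harris conjecture, a general Artinian reduction of
$A/I_\Gamma$ has the Hilbert function of a monomial quotient of
$\Bbbk[x_1,\ldots,x_n]/(x_1^d,\ldots,x_n^d)$. Counting the divisors of a
non-zero monomial of top degree gives
\begin{equation}
\label{eq:EGH}
\deg\Gamma\geq d^m(s+1).
\end{equation}
By \cite{OAI26a} this holds in characteristic zero. A complete intersection of
$m$ forms of degree $d$ in $\PP^m$ has degree $d^m$ and regularity $m(d-1)$, so
it attains \eqref{eq:EGH}.
\end{discussion}

\begin{example}
\label{ex:excess}
An isolated set need not lie on such a complete intersection. Let
$Z\subseteq\PP^3_{\mathbb C}$ be a line. Let $f_1,f_2$ be general cubics and
$\ell$ a general linear form vanishing on $Z$, and let $q$ be a general
quadric. Then $V(f_1,f_2,\ell q)$ consists of $Z$ and a set $\Gamma$ of $20$
points, of which $16$ lie on $V(q)$ and the other $4$ span $V(\ell)$. By the
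Cayley--Bacharach theorem for the $18$ points $V(f_1,f_2,q)$ (see
\cite{EGH96}), a cubic through the first $16$ points has the form
$c_1f_1+c_2f_2+\ell'q$. If it passes through the other four, then $\ell'$ is a
multiple of $\ell$. So every cubic through $\Gamma$ contains $Z$.
\end{example}

\begin{remark}
\label{rem:modp}
Suppose that $\Bbbk$ has characteristic zero and that $\Gamma$ is isolated in
degree $d$. Then over some finite field there is a subscheme, isolated in
degree $d$, with the same Hilbert function, and it is geometrically reduced if
$\Gamma$ is.

Indeed, let $I$ be as in the definition. Choose a form $g$ of positive degree
such that $U=V(I)\smallsetminus V(g)$ is finite and contains $\Gamma$. These
data descend to a finitely generated $\ints$-subalgebra
$\Lambda\subseteq\Bbbk$. After enlarging $\Lambda$, we may assume that
$U_\Lambda$ is finite over $\Lambda$, and that
$\Gamma_\Lambda\subseteq U_\Lambda$ is free of rank $N=\deg\Gamma$ over
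$\Lambda$, and \'etale if $\Gamma$ is reduced. By generic freeness we may also
assume that the maps
$\Lambda[x_0,\ldots,x_n]_j\to H^0(\calO_{\Gamma_\Lambda}(j))$ have free
cokernels for $0\le j\leq N$. The fibre over a closed point of $\Spec\Lambda$
has the required properties.
\end{remark}

The next lemma is a version for modules of the argument of \cite{CP99}.

\begin{lemma}
\label{lem:koszul}
Let $M$ be a finitely generated graded $A$-module with $H^i_\frakm(M)_j=0$ for
all $i$ and all $j\geq0$. Let $\Gamma$ be a finite subscheme and
$f_1,\ldots,f_a\in I_\Gamma$ forms. Set
$Z=\Supp\widetilde M\cap V(f_1,\ldots,f_a)$, and suppose that each point of
$Z\cap\Gamma$ is isolated in $Z$. If $\calG$ is a coherent quotient of
$\widetilde M$ annihilated by $I_\Gamma$, then $M_j\to H^0(\calG(j))$ is
surjective for all $j\geq\sum_i\deg f_i$.
\end{lemma}

\begin{proof}
Let $\calK$ be the Koszul complex of $f_1,\ldots,f_a$ on $\widetilde M(j)$,
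placed in cohomological degrees $-a,\ldots,0$. Its terms are sums of sheaves
$\widetilde M(t)$ with $t\geq0$. Such a sheaf has global sections $M_t$ and no
higher cohomology. Hence $M_j\to\HH^0(\PP^n,\calK)$ is surjective.

Set $Z_0=Z\cap\Gamma$. Since $Z\smallsetminus Z_0$ is closed, there is an
affine open set $\Omega$ with $\Omega\cap Z=Z_0$. Let
$\Omega'=\PP^n\smallsetminus Z_0$. The complex $\calK$ is exact outside $Z$, and
in particular on $\Omega\cap\Omega'$. The Mayer--Vietoris sequence gives
\[
\HH^0(\PP^n,\calK)=\HH^0(\Omega,\calK)\oplus\HH^0(\Omega',\calK).
\]
As $\Omega$ is affine, the first summand is the module of sections over
$\Omega$ of the sheaf associated with $(M/(f_1,\ldots,f_a)M)(j)$. The sheaf
$\calG(j)$ is a quotient of this one and is supported on $Z_0\subseteq\Omega$.
So the first summand maps onto $H^0(\calG(j))$.
\end{proof}

\section{Regularity}
\label{sec:regularity}

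The following is our main theorem.

\begin{theorem}
\label{thm:main}
Let $\Bbbk$ be any field, and let $\Gamma\subseteq\PP^n$ be a finite subscheme
of degree $N\geq1$ that is isolated in degree $d$. Let $a$ and $L$ be positive
integers with $H_\Gamma(L)<\binom{a+L}{a}$, and set
\[
k_0=(a-1)(d-1)+(a+2)L-2.
\]
\begin{enumerate}
\item If $\Gamma$ is geometrically reduced, then $\reg\Gamma\leq k_0$.
\item In general, $\reg\Gamma\leq k_0+a(L-1)\log_2N$.
\end{enumerate}
\end{theorem}

We start with Kronecker's parametrization. Suppose that $\Bbbk$ is
algebraically closed and that $1\leq a\leq n$. Let $t_{ij}$, for $0\leq i\leq a$
and $0\leq j\leq n$, be indeterminates. Let $K$ be an algebraic closure of
$K_0=\Bbbk(t_{ij})$, and set
\[
A_K=A\otimes_\Bbbk K,\qquad u_i=\sum_jt_{ij}x_j\in A_K,\qquad
B=K[y_0,\ldots,y_a].
\]
The linear forms $u_0,\ldots,u_a$ are independent over $K$. Given a graded
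quotient $R$ of $A$ and $b\in B$, write $\overline b$ for the image of
$b(u_0,\ldots,u_a)$ in $R_K=R\otimes_\Bbbk K$.

\begin{lemma}
\label{lem:kronecker}
Let $R$ be a non-zero graded quotient of $A$ with
$\dim_\Bbbk R_L<\binom{a+L}{a}$. Then at least one of the following holds.
\begin{enumerate}
\item There is a non-zero homogeneous $w\in R_K$ of degree less than $L$ with
$w^2=0$.
\item For some $e$ with $1\leq e\leq L$, there are a non-zero $P\in B_e$ with
$\overline P=0$, a form $h\in B_{e-1}$ with $\overline h\neq0$, and a
$K$-algebra homomorphism $\gamma:A_K\to B$ sending linear forms into $B_e$,
such that
\begin{equation}
\label{eq:gamma}
\gamma(u_i)=hy_i\quad(0\leq i\leq a),\qquad
\overline{\gamma(\ell)}=\overline h\,\ell\ \text{ in $R_K$ for all }
\ell\in(A_K)_1.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The map $K_0[y_0,\ldots,y_a]\to R\otimes_\Bbbk K_0$, $y_i\mapsto u_i$, is not
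injective in degree $L$. Let $P$ be a non-zero form of least degree $e$ in its
kernel, so that $1\leq e\leq L$. Kernels commute with field extensions, so
$\overline b\neq0$ for every non-zero form $b\in B$ of degree less than $e$.

Suppose that all $\partial P/\partial y_i$ are zero. Then the characteristic
$p$ is positive and $P=b^p$ for some form $b\in B$. We have
$\overline b\neq0$ and $\overline b{}^{\,p}=0$. The last non-zero power of
$\overline b$ satisfies (i).

Otherwise, fix $i$ such that $h=\partial P/\partial y_i\neq0$. Then
$\overline h\neq0$. The derivation $\partial/\partial t_{ij}$ of $K_0$ extends
$R$-linearly to $R\otimes_\Bbbk K_0$. Applying it to the equation
$P(u_0,\ldots,u_a)=0$ gives
\[
\overline h\,x_j=\overline{g_j},\qquad\text{where }
g_j=-\partial P/\partial t_{ij}\in B_e
\]
is obtained by differentiating the coefficients of $P$. Hence for every
$\ell\in(A_K)_1$ there is a form $g\in B_e$ with
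$\overline g=\overline h\,\ell$. Extend $u_0,\ldots,u_a$ to a basis of
$(A_K)_1$, and let $\gamma$ send each basis element to such a form, choosing
$hy_0,\ldots,hy_a$ for $u_0,\ldots,u_a$.
\end{proof}

The image of $\gamma$ may have large regularity. The next lemma provides a
module over it whose regularity is small.

\begin{lemma}
\label{lem:frobenius}
Suppose that $K$ has characteristic $p>0$, and let $\gamma$ be as in
Lemma~\ref{lem:kronecker}\textup{(ii)}. There are a finitely generated graded
$A_K$-module $M$ annihilated by $\ker\gamma$, an element $\mu_0\in M_0$, and a
$K$-linear map $\psi:M\to B$ such that:
\begin{enumerate}
\item $H^i_\frakm(M)_j=0$ for all $i$ and all $j\geq0$;
\item $\psi(f\cdot\mu)=\gamma(f)\psi(\mu)$ for all $f\in A_K$ and $\mu\in M$;
\item $\psi(M_j)\subseteq B_{je}$ for all $j$, and $\psi(\mu_0)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $D=A_K/\ker\gamma$ is a standard graded domain with $D_1\neq0$. Choose
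$m\geq0$ such that $H^i_\frakm(D)_t=0$ for all $i$ and all $t\geq m$. Then
choose a power $q$ of $p$ with $q>me$. Set
\[
M=\bigoplus_{j\geq0}M_j,\qquad M_j=D_{m+qj},\qquad f\cdot\mu=f^q\mu.
\]
Since $K$ is perfect, $D$ is finitely generated for this action of $A_K$. Since
$m<q$, the module $M$ is the direct summand of $D$ formed by the components of
degree congruent to $m$ modulo $q$. So $M$ is finitely generated. The \v Cech
complex gives $H^i_\frakm(M)_j=H^i_\frakm(D)_{m+qj}$, which proves (i).

Every $b\in B$ has a unique expression $b=\sum_\alpha b_\alpha^q\,y^\alpha$
with $b_\alpha\in B$, where $\alpha$ runs over $\{0,\ldots,q-1\}^{a+1}$. Choose
$0\neq\mu_0\in D_m$ and a monomial $y^\alpha$ that occurs in $\gamma(\mu_0)$.
Its degree is $me<q$, so $\alpha$ belongs to this index set. Define
$\psi(\mu)=\gamma(\mu)_\alpha$. This map is additive, and (ii) follows from the
uniqueness of the expression. If $\mu\in M_j$, then $\gamma(\mu)$ has degree
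$me+qje$, so $\psi(\mu)\in B_{je}$. Finally, $\psi(\mu_0)$ is a non-zero
constant, and we rescale $\mu_0$ to make it $1$.
\end{proof}

We can now show that $F_{k_0}$ contains an ideal generated by a power of an
element of low degree.

\begin{proposition}
\label{prop:ideal}
Let $\Gamma$, $a$, $L$ and $k_0$ be as in Theorem~\ref{thm:main}. Suppose that
$\Bbbk$ is algebraically closed of positive characteristic and that $a\leq n$.
Extend scalars to $K$, and let $O$ and $F_j$ be as in \eqref{eq:filtration}.
Then there is a non-zero $w\in F_{L-1}$ with
\[
w^{a+1}O\subseteq F_{k_0}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:kronecker} to $R=A/I_\Gamma$. In case (i) we get a
non-zero $w\in F_{L-1}$ with $w^{a+1}=0$, and we are done. In case (ii), take
$M$, $\mu_0$ and $\psi$ from Lemma~\ref{lem:frobenius}. From now on everything
is over $K$, and we drop the subscript.

We first map a truncation of $M$ to $R$. We have $\dim M\leq\dim B=a+1$, so
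Lemma~\ref{lem:frobenius}(i) gives $\reg M\leq a$. Hence $M_{\geq a}$ is
generated by $M_a$, and its relations are generated by linear ones
\cite{EG84}. For $\mu\in M_a$, set
\[
\Theta(\mu)=\overline h\cdot\overline{\psi(\mu)}\in R_{a+\sigma},\qquad
\text{where }\sigma=(a+1)(e-1).
\]
This is $K$-linear in $\mu$. If $\sum_jx_j\cdot\nu_j=0$ with $\nu_j\in M_a$,
then \eqref{eq:gamma} gives
\[
\sum_jx_j\Theta(\nu_j)=\sum_j\overline{\gamma(x_j)\psi(\nu_j)}
=\overline{\psi\Bigl(\sum_jx_j\cdot\nu_j\Bigr)}=0.
\]
Therefore $\Theta$ extends to a graded $A$-linear map
$M_{\geq a}\to R(\sigma)$. With $z$ as in Section~\ref{sec:isolated},
\begin{equation}
\label{eq:theta}
\Theta(z^a\cdot\mu_0)=\overline h\cdot\overline{\gamma(z)}{}^{\,a}
=\overline h{}^{\,a+1}z^a.
\end{equation}
Let $\calG\subseteq\calO_\Gamma(\sigma)$ be the image of the induced map of
sheaves $\widetilde M\to\calO_\Gamma(\sigma)$.

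Next we choose forms for Lemma~\ref{lem:koszul}. The support of $\widetilde M$
lies in $Y=V(\ker\gamma)$, which is integral of dimension at most $a$. Let
$f_1=P(u_0,\ldots,u_a)$. This form belongs to $I_\Gamma$, and
$\gamma(f_1)=h^eP\neq0$. So $Y\cap V(f_1)$ has dimension at most $a-1$.

Let $I\subseteq I_\Gamma$ be an ideal showing that $\Gamma$ is isolated in
degree $d$. The forms in $I_d$ cut out $V(I)$, which contains no irreducible
variety of positive dimension through a point of $\Gamma$. We can therefore
choose $f_2,\ldots,f_a\in I_d$ successively so that $f_i$ vanishes identically
on no positive-dimensional irreducible component of
$Y\cap V(f_1,\ldots,f_{i-1})$ that meets $\Gamma$. After these $a-1$ steps,
every point of $\Gamma$ that lies on $Y\cap V(f_1,\ldots,f_a)$ is isolated in
it.

Set $j=\sum_i\deg f_i=e+(a-1)d$, and note that $j\geq a$. By
Lemma~\ref{lem:koszul},
\[
H^0(\calG(j))=\Theta(M_j)\subseteq R_{j+\sigma}.
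\]
After division by $z^{j+\sigma}$, the left side is an ideal of $O$ and the
right side is $F_{j+\sigma}$. By \eqref{eq:theta} this ideal contains
$w^{a+1}$, where $w=\overline h/z^{e-1}$ is a non-zero element of $F_{e-1}$.
Finally,
\[
j+\sigma=(a-1)(d-1)+(a+2)e-2\leq k_0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Remark~\ref{rem:modp} and the first paragraph of
Section~\ref{sec:isolated}, we may assume that $\Bbbk$ is algebraically closed
of positive characteristic and that $a\leq n$. Fix $a$, $L$ and $d$. We use
induction on $N$, over all such fields at once. The hypotheses pass to
non-empty subschemes of $\Gamma$. If $\reg\Gamma\leq k_0$, as is the case for
$N=1$, there is nothing to prove. So suppose that $k=\reg\Gamma-1\geq k_0$.

Choose a non-zero linear functional $c$ on $O$ that vanishes on $F_k$. Let $O'$
be the quotient of $O$ by the ideal $\{f:c(fO)=0\}$, and let
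$\Gamma'=\Spec O'\subseteq\Gamma$. Then $O'\neq0$, and the bilinear form
$(f,g)\mapsto c(fg)$ on $O'$ is non-degenerate. It remains so over $K$. Apply
Proposition~\ref{prop:ideal} to $\Gamma'$, and write $F'_j$ for the filtration
of $O'$, now over $K$. We obtain $0\neq w\in F'_{L-1}$ with
\[
w^{a+1}O'\subseteq F'_{k_0}\subseteq F'_k\subseteq\ker c.
\]
Non-degeneracy forces $w^{a+1}=0$. This is impossible if $\Gamma$ is reduced,
which proves (i).

In general, let $v$ be the last non-zero power of $w$. Then
$v\in F'_{a(L-1)}$ and $v^2=0$. Let $\Gamma''=\Spec O'/(0:v)$. Since
$vO'\subseteq(0:v)$, we have
\[
1\leq\deg\Gamma''=\dim_KvO'\leq N/2.
\]
The functional $f\mapsto c(vf)$ on $O'/(0:v)$ is non-zero, and it vanishes on
the image of $F'_{k-a(L-1)}$. Hence $\reg\Gamma''>k-a(L-1)$. By induction,
\[
\reg\Gamma=k+1\leq\reg\Gamma''+a(L-1)
\leq k_0+a(L-1)\log_2(N/2)+a(L-1).
\]
This proves (ii).
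\end{proof}

\begin{corollary}
\label{cor:polylog}
Let $\Gamma$ have degree $N\geq1$ and be isolated in degree $d$. Set
$\lambda=\lfloor\log_2N\rfloor+1$. Then
$\reg\Gamma\leq\lambda(d+\lambda^2+1)$. If $\Gamma$ is geometrically reduced,
then $\reg\Gamma\leq\lambda(d+\lambda+1)$.
\end{corollary}

\begin{proof}
Since $\binom{2\lambda}{\lambda}\geq2^\lambda>N$, we may take $a=L=\lambda$.
Then $k_0\leq\lambda(d+\lambda+1)$ and
$a(L-1)\log_2N\leq\lambda^3-\lambda^2$.
\end{proof}

The next statement needs no assumption on the solutions at infinity.

\begin{corollary}
\label{cor:GB}
Let $J\subseteq\Bbbk[x_1,\ldots,x_n]$ be an ideal of finite colength $N\geq1$,
generated by polynomials of degree at most $d$. Set
$\lambda=\lfloor\log_2N\rfloor+1$. For every monomial order that refines the
degree, the reduced Gr\"obner basis of $J$ consists of polynomials of degree at
most $\lambda(d+\lambda^2+1)+1$.
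\end{corollary}

\begin{proof}
Let $I$ be generated by the homogenizations of the given generators. Then
$\Gamma=\Spec\Bbbk[x_1,\ldots,x_n]/J$ is the open subscheme $x_0\neq0$ of
$V(I)$, so it is isolated in degree $d$. There are $H_\Gamma(j)$ standard
monomials of degree at most $j$. Hence all standard monomials have degree at
most $\reg\Gamma$, and the initial ideal is generated in degrees at most
$\reg\Gamma+1$.
\end{proof}

\subsection*{Equations of large degree}
Let $\rho(d,N)$ be the largest regularity of a subscheme of degree at most $N$
that is isolated in degree $d$, over all fields and all $n$. The next corollary
shows that, to first order in $d$, neither excess components nor additional
variables allow more than \eqref{eq:EGH} does.

\begin{corollary}
\label{cor:sharp}
If $\tau>0$ is not an integer, then
$\lim_{d\to\infty}\rho(d,d^\tau)/d=\lfloor\tau\rfloor$.
\end{corollary}

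\begin{proof}
Let $m=\lfloor\tau\rfloor$. Complete intersections give
$\rho(d,d^\tau)\geq m(d-1)$. Take $a=m+1$ and
$L=\lceil(a!\,d^\tau)^{1/a}\rceil$. Then $\binom{a+L}{a}>L^a/a!\geq d^\tau$, and
$L\log d=o(d)$ because $\tau<a$. Theorem~\ref{thm:main}(ii) gives
$\rho(d,d^\tau)\leq md+o(d)$.
\end{proof}

\subsection*{Hilbert functions of components}
Let $\Bbbk$ be algebraically closed. If $X$ is reduced of pure dimension $m$
and degree $\delta$, then $H_X(j)\leq\delta\binom{j+m}{m}$ \cite{Cha89}.
Chardin and Philippon \cite{CP99} proved a matching lower bound for components
of a system of degree $d$, with a shift governed by $(n-m)(d-1)$. The shift can
be made independent of $n$.

\begin{corollary}
\label{cor:hilbert}
Let $I$ be generated by forms of degree at most $d$. Let $X$ be a union of
$m$-dimensional irreducible components of $V(I)$, with its reduced structure,
and let $\delta=\deg X\ge1$. Set $\lambda=\lfloor\log_2\delta\rfloor+1$ and
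$\kappa=\lambda(d+\lambda+1)$. Then
\[
H_X(j)\geq\delta\binom{j-\kappa+m}{m}\qquad\text{for all }j\geq\kappa.
\]
\end{corollary}

\begin{proof}
General linear forms $\ell_0,\ldots,\ell_m$ define a finite map
$\pi:X\to\PP^m$, and $\pi_*\calO_X$ has rank $\delta$. The fibre
$\Gamma=X\cap V(\ell_1,\ldots,\ell_m)$ consists of $\delta$ reduced points. None
of them lies on another component of $V(I)$, since those meet $X$ in dimension
less than $m$. So $\Gamma$ is isolated in degree $d$.

By Corollary~\ref{cor:polylog}, there are forms $b_1,\ldots,b_\delta$ of degree
$\kappa$ that restrict to a basis of $H^0(\calO_\Gamma(\kappa))$. By Nakayama's
lemma they generate $\pi_*\calO_X(\kappa)$ near $\pi(\Gamma)$, so they form a
basis at the generic point of $\PP^m$. They therefore generate a free
$\Bbbk[\ell_0,\ldots,\ell_m]$-submodule of $A/I_X$ of rank $\delta$.
\end{proof}

\subsection*{Sumsets}
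Binomial systems often have excess components in the coordinate hyperplanes.
For these systems Corollary~\ref{cor:polylog} has a combinatorial meaning. Let
$E$ be a subset of an abelian group, and write $jE$ for its $j$-fold sumset. A
map $\phi:E\to\ints$ is a \emph{Freiman homomorphism of order $d$} if
$\sum_{i=1}^d\phi(\alpha_i)=\sum_{i=1}^d\phi(\beta_i)$ whenever
$\alpha_i,\beta_i\in E$ and $\sum_{i=1}^d\alpha_i=\sum_{i=1}^d\beta_i$.

\begin{corollary}
\label{cor:sumsets}
Let $G$ be a finite abelian group and $E\ni0$ a generating set. Suppose that
every Freiman homomorphism $E\to\ints$ of order $d$ is constant. Then
$\kappa E=G$, where $\kappa=\lambda(d+\lambda+1)$ and
$\lambda=\lfloor\log_2|G|\rfloor+1$.
\end{corollary}

\begin{proof}
Let $\Gamma\subseteq\PP^{|E|-1}_{\mathbb C}$ consist of the $|G|$ points
$(\chi(\alpha))_{\alpha\in E}$, where $\chi$ runs over the characters of $G$.
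Linear independence of characters gives $H_\Gamma(j)=|jE|$. The ideal
$I_\Gamma$ contains the binomials
$x_{\alpha_1}\cdots x_{\alpha_d}-x_{\beta_1}\cdots x_{\beta_d}$ with
$\sum\alpha_i=\sum\beta_i$. Their zeros in the open torus form the group
$\Hom(W,\mathbb C^*)$, where $W$ is the quotient of
$\ints^{E\smallsetminus\{0\}}$ by the corresponding relations. The hypothesis
says that $\Hom(W,\ints)=0$, so $W$ is finite. Thus $\Gamma$ is isolated in
degree $d$, and $H_\Gamma(\kappa)=|G|$.
\end{proof}

\section{The regularity of curves reduces to the finite case}
\label{sec:curves}

In this section $\Bbbk$ is algebraically closed and $C\subseteq\PP^n$ is an
integral curve of degree $\delta$. If $C$ is non-degenerate, then
$\reg C\leq\delta-n+1$, by Gruson, Lazarsfeld and Peskine \cite{GLP83}. If $C$
is a smooth complex curve cut out by forms of degree at most $d$, then
$\reg C\leq(n-1)(d-1)$, by Bertram, Ein and Lazarsfeld \cite{BEL91}. Even for
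$d=2$, both bounds can be linear in $\delta$. We obtain a polylogarithmic bound
by finding an element of low degree in the conductor and applying
Corollary~\ref{cor:polylog} to its zero scheme, which need not be reduced.

\begin{theorem}
\label{thm:curves}
Let $I\subseteq I_C$ be generated by forms of degree at most $d$. Suppose that
$C$ is, as a set, a connected component of $V(I)$, and that $V(I)$ is reduced
at the generic point of $C$. Set $a=\lfloor\log_2\delta\rfloor+2$ and
$\lambda=\lfloor\log_2(\delta da^2)\rfloor+1$. Then
\[
\reg C\leq\lambda(da^2+\lambda^2+1)=O\bigl(d\log^3(2d\delta)\bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $a\leq n$. We have
\[
H_C(a)\leq\delta(a+1)<2^{a-1}(a+1)\leq\binom{2a}{a}.
\]
So Lemma~\ref{lem:kronecker} applies to $R=A/I_C$ with $L=a$. Case (ii) holds,
because $R_K$ is a domain. We work over $K$ and drop the subscript.

Let $Q$ be the fraction field of $R$. Let $T=K[u_0,u_1]$, with fraction field
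$Q_0$. The linear space $V(u_0,u_1)$ is generic, so it misses $C$ and the
tangent line at some smooth point of $C$. Hence $R$ is finite over $T$, and $Q$
is separable over $Q_0$. By \eqref{eq:gamma}, $Q=Q_0[u_2,\ldots,u_a]$.

Let $f$ run over generators of $I$ of degree at most $d$. The forms
$\gamma(f)\in B$ have degree at most $da$, and $\overline{\gamma(f)}=0$ by
\eqref{eq:gamma}. We claim that the matrix
\[
\Bigl(\overline{\partial\gamma(f)/\partial y_i}\Bigr)_{f,\ 2\leq i\leq a}
\]
has rank $a-1$ over $Q$. Let $(\xi_2,\ldots,\xi_a)$ be in its kernel, and put
$\xi_0=\xi_1=0$. The homomorphism
$\eta:B\to Q[\varepsilon]/(\varepsilon^2)$,
$y_i\mapsto u_i+\varepsilon\xi_i$, kills every $\gamma(f)$, and $\eta(h)$ is a
unit. Define a $K$-algebra homomorphism
$\theta:A\to Q[\varepsilon]/(\varepsilon^2)$ by
$\theta(\ell)=\eta(\gamma(\ell))/\eta(h)$ for linear forms $\ell$. Then
$\theta(I)=0$. By \eqref{eq:gamma}, $\theta$ reduces modulo $\varepsilon$ to the
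natural map $A\to Q$, and $\theta(u_i)=u_i+\varepsilon\xi_i$.

Thus $\theta$ extends to the localization $A_{I_C}$, whose maximal ideal is
generated by $I$ by hypothesis. So $\theta$ factors through $Q$, and it gives a
$K$-derivation of $Q$ with $u_i\mapsto\xi_i$. This derivation vanishes on
$Q_0$, and hence on $Q$ by separability. Therefore all $\xi_i$ are zero, which
proves the claim.

Choose $g_2,\ldots,g_a$ among the $\gamma(f)$ so that
\[
w=\det\bigl(\overline{\partial g_i/\partial y_j}\bigr)_{2\leq i,j\leq a}\neq0.
\]
Then $w$ is a homogeneous element of $R$ of degree less than $da^2$. We show
that $ws\in R$ for every $s\in Q$ that is integral over $R$. This is the
classical argument with the Noether different; see \cite{Kun86}.

Taking divided differences of the $g_i$ in the variables $y_2,\ldots,y_a$ gives
equations
\[
0=\sum_{j=2}^ag_{ij}\,(u_j\otimes1-1\otimes u_j)\qquad(2\leq i\leq a)
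\]
in $R\otimes_TR$, where multiplication maps $g_{ij}$ to
$\overline{\partial g_i/\partial y_j}$. Write
$\det(g_{ij})=\sum_\nu b_\nu\otimes b'_\nu$, so that $\sum_\nu b_\nu b'_\nu=w$.
By Cramer's rule this determinant annihilates each
$u_j\otimes1-1\otimes u_j$. Let $\iota$ be a $Q_0$-embedding of $Q$ into an
algebraic closure of $Q$, other than the inclusion. It moves some $u_j$, so
$\sum_\nu b_\nu\,\iota(b'_\nu)=0$. Summing over all embeddings, we get
\[
ws=\sum_\nu b_\nu\Tr_{Q/Q_0}(b'_\nu s).
\]
The elements $b'_\nu s$ are integral over the normal domain $T$, so their
traces lie in $T$. Hence $ws\in R$. In particular,
\begin{equation}
\label{eq:conductor}
w\cdot H^0(\calO_C(j))\subseteq R\qquad\text{for all }j.
\end{equation}

Let $\Gamma\subseteq C$ be the zero scheme of $w$, possibly empty, and let
$\Gamma_0$ be a general hyperplane section of $C$. Both have degree at most
$\delta da^2$. Both are isolated in degree $da^2$, because $C$ is open in
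$V(I)$. Set $\kappa=\lambda(da^2+\lambda^2+1)$. By
Corollary~\ref{cor:polylog}, $R_j$ maps onto $H^0(\calO_\Gamma(j))$ and onto
$H^0(\calO_{\Gamma_0}(j))$ for all $j\geq\kappa$.

The kernel of $H^0(\calO_C(j))\to H^0(\calO_\Gamma(j))$ lies in $R_j$, by
\eqref{eq:conductor}. So $H^0(\calO_C(j))=R_j$, that is, $H^1_\frakm(R)_j=0$,
for $j\geq\kappa$. The sequence
\[
0\to\calO_C(j-1)\to\calO_C(j)\to\calO_{\Gamma_0}(j)\to0
\]
shows that $H^1(\calO_C(j-1))\to H^1(\calO_C(j))$ is injective for
$j\geq\kappa$. By Serre vanishing, $H^2_\frakm(R)_j=H^1(\calO_C(j))=0$ for
$j\geq\kappa-1$. Therefore $\reg C\leq\kappa$.
\end{proof}

\end{document}
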